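\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}\newcommand{\mm}{\mathfrak m}
\newcommand{\tu}{\tilde u}\newcommand{\tO}{\tilde\Omega}
\DeclareMathOperator{\Arg}{Arg}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mult}{Mult}\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Rational Tropical Curves on Elliptic K3 Surfaces and the Yau--Zaslow Formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
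\maketitle

\section*{Abstract}
We count closed rational tropical curves on the base of an elliptic K3 surface with $24$ nodal fibres. We prove that the count is a deformation invariant and compute it in every class, primitive or not. With Mikhalkin's multiplicities it is given by the Yau--Zaslow formula, and with Block--G\"ottsche multiplicities by the Katz--Klemm--Vafa formula. This yields a correspondence theorem between closed tropical curves and reduced Gromov--Witten invariants of K3 surfaces. The computation is tropical and uses a degeneration to four singular fibres of type $I_0^*$.

\section{Introduction}

The Strominger--Yau--Zaslow picture \cite{SYZ}, as developed by Kontsevich--Soibelman \cite{KS1} and Gross--Siebert \cite{GS}, predicts that holomorphic curves in a Calabi--Yau manifold are counted by tropical curves in the base of a special Lagrangian fibration. The model statement is Mikhalkin's correspondence theorem for toric surfaces \cite{Mi}. Block and G\"ottsche \cite{BG} refined Mikhalkin's multiplicity to a Laurent polynomial, and Bousseau \cite{Bo1} showed that the refinement records higher genus invariants with a $\lambda_g$ insertion. There are now correspondence theorems for log Calabi--Yau and almost toric del Pezzo surfaces \cite{GPS}\cite{Gr}\cite{VW}, and Blomme \cite{Bl2} has developed the tropical theory of abelian surfaces.

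For a K3 surface the base is a sphere with $24$ singular points. Lin \cite{L1}\cite{L2} defined a count of tropical discs on this sphere and identified it with open Gromov--Witten invariants. In \cite{L3} he let the singular fibres collide. He found the local counts at fibres of type $I_n$, $II$, $III$ and $IV$, and obtained partial results for type $I_0^*$. These results concern discs. The central enumerative fact about K3 surfaces concerns closed curves: it is the Yau--Zaslow formula \cite{YZ}, proved in \cite{Be}\cite{BL} for primitive classes and in \cite{KMPS} in general. Its higher genus extension was predicted by Katz--Klemm--Vafa \cite{KKV} and proved in \cite{MPT}\cite{PT}. To our knowledge no tropical counterpart has been established, even for primitive classes. This leaves two questions.

\begin{question}
Is the weighted number of closed rational tropical curves in the base of a K3 surface finite and invariant under deformation?
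\end{question}
\begin{question}
Does it agree with the count of holomorphic curves?
\end{question}

We answer both. Let $X\to B$ be an elliptic K3 surface with a section, fibre class $f$ and holomorphic $2$-form $\Omega$. A tropical curve has a class $\beta$ in $\Lambda=f^\perp/\Z f$, and it lives in the affine structure on $B$ determined by the phase of $Z_\beta=\int_\beta\Omega$. Put $[k]=(y^k-y^{-k})/(y-y^{-1})$. We weight a trivalent vertex by its Block--G\"ottsche multiplicity, and a leaf of weight $k$ at a singular point by $(-1)^{k-1}/(k[k])$. Other vertices are resolved by perturbation (Definition \ref{mult}). Let $N_\beta(y)$ be the weighted number of rational tropical curves in class $\beta$. Define
\[
\Phi(y,q)=q\prod_{n\ge1}(1-q^n)^{20}(1-y^2q^n)^2(1-y^{-2}q^n)^2,\qquad
\frac1{\Phi(y,q)}=\sum_{n\in\Z} c_n(y)q^n .
\]

\begin{thm}\label{main}
Suppose that $X$ has $24$ singular fibres of type $I_1$, and let $\beta\in\Lambda$ satisfy $Z_\beta\ne0$. Then there are finitely many rational tropical curves in class $\beta$, and
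\begin{equation}\label{formula}
N_\beta(y)=\sum_{k\mid\beta}\frac{c_{\beta^2/2k^2}(y^k)}{k^2[k]^2}.
\end{equation}
\end{thm}

For primitive $\beta$ with $\beta^2=-2,0,2,4,\dots$, the values $N_\beta(1)$ are the Yau--Zaslow numbers $1,24,324,3200,\dots$. In particular every class with $\beta^2\ge-2$ and $Z_\beta\neq0$ contains a rational tropical curve.

For a class $\hat\beta$ in the K3 lattice, let $R_g(\hat\beta)$ be the reduced genus $g$ Gromov--Witten invariant with insertion $(-1)^g\lambda_g$, computed on any K3 surface where $\hat\beta$ is a curve class. The base does not see multiples of $f$, so one has to average over the lifts of $\beta$.

\begin{cor}\label{corr}
Let $\beta$ be as in Theorem \ref{main}, of divisibility $d$, and let $\hat\beta\in f^\perp$ be its lift orthogonal to the section. Then
\[
N_\beta(e^{i\hbar/2})=\Big(2\sin\frac\hbar2\Big)^2\cdot\frac1d\sum_{j=0}^{d-1}\sum_{g\ge0}R_g(\hat\beta+jf)\,\hbar^{2g-2}.
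\]
\end{cor}

The proof of Theorem \ref{main} uses neither Floer theory nor the known formulas for $R_g$. The corollary follows by comparison with \cite{PT}. It is an equality of numbers, and we do not lift individual tropical curves.

We first prove that $N_\beta$ depends only on the square and the divisibility of $\beta$. We then let the $24$ nodes collide into the four $I_0^*$ fibres of a Kummer surface. The lattice spanned by the components of these fibres has a character $\chi$ at which all the local disc counts vanish. A curve of positive square in the flat base has at least three leaves, so suitable generating functions of the $N_\beta$ vanish to third order at $\chi$. Together with the counts in classes of negative square, this vanishing determines all the $N_\beta$. Two theta function identities then identify the answer. Kummer surfaces were used in the opposite direction in \cite{Ro}\cite{BOPY}, where counts of hyperelliptic curves are deduced from the Yau--Zaslow formula. Disc counts near this orbifold limit also appear in the physical work \cite{KTZ}.

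Section 2 recalls the affine structures and their local models. In Section 3 we define the counts and prove their invariance. Section 4 studies the degenerations to fibres of type $I_2$ and $I_0^*$. Section 5 completes the proofs.

\section{Affine Structures on Elliptic K3 Surfaces}

\subsection{Central Charges}
All elliptic K3 surfaces have a section and come with a choice of $\Omega$. We call $X$ \emph{nodal} if its singular fibres are all of type $I_1$. Let $L_u$ be the fibre over $u$, let $\Delta\subset B$ be the discriminant, and put $B_0=B\setminus\Delta$. The lattice $\Lambda$ is even and unimodular of signature $(2,18)$.

For $u\in B_0$ let $\Gamma_u$ be the kernel of $H_2(X,L_u)\to H_2(B,u)$. These groups form a local system, and
\[
0\to\Lambda\to\Gamma_u\xrightarrow{\ \partial\ }H_1(L_u)\to0
\]
is exact. The central charge $Z_\gamma(u)=\int_\gamma\Omega$ is holomorphic in $u$. Its differential depends only on $w=\partial\gamma$. We denote it by $dZ_w$; it vanishes nowhere if $w\ne0$.

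For each phase $\vartheta$ the functions $\im(e^{-i\vartheta}Z_\gamma)$ define an integral affine structure on $B_0$. Up to a shift of $\vartheta$, this is the complex affine structure of \cite{L3}. The intersection form of $L_u$ identifies $H_1(L_u)$ with the lattice of integral tangent vectors. We fix the sign so that $e^{-i\vartheta}dZ_w(w)>0$. The locus $\Arg Z_\gamma=\vartheta$ is then an affine line in the direction $\partial\gamma$.

\subsection{The Two Local Models}\label{models}
Near a point of $B_0$ the affine structure is that of the plane $\R^2$. Near a fibre of type $I_1$ it is that of the \emph{focus-focus plane} $\F$ near its origin \cite{KS1}. This is $\R^2$, with coordinates $(x,h)$ and the two charts
\[
(x,h)\ \text{ off }\{h=0,\ x\le0\},\qquad (x-h^+,h)\ \text{ off }\{h=0,\ x\ge0\},
\]
where $h^+=\max(h,0)$. The vanishing cycle is horizontal. The identifications with the models are given by periods, so they vary continuously with $(X,\vartheta)$. We will use the function
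\[
\psi=\max(x,\ h^+-x,\ -h)
\]
on $\F$. It is homogeneous, positive away from the origin, and convex in both charts.

In either model, a line with direction vector $w$ through a point $z$ has \emph{moment} $z\wedge w$, which does not depend on $z$ or on the chart. The moment of the line $\Arg Z_\gamma=\vartheta$ is, up to a fixed sign, the value of $\im(e^{-i\vartheta}Z_\gamma)$ at the origin.

\section{Tropical Curves on K3 Surfaces with Type $I_1$ Singular Fibres}

In this section $X$ is nodal. The following is the closed version of the tropical discs of \cite{L2}. As there, vertices may lie over $\Delta$.

\begin{definition}\label{curve}
A \emph{rational tropical curve} of phase $\vartheta$ is a triple $C=(\phi,T,w)$. Here $T$ is a finite tree with at least one edge and $\phi:T\to B$ is continuous. Each oriented edge $e$ carries a nonzero flat section $w_e$ of the local system $H_1(L)$ along its interior, which changes sign with the orientation. We require:
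\begin{enumerate}
\item the interior of $e$ is immersed in $B_0$, with tangent vector a positive multiple of $w_e$;
\item at each vertex $v$, the sum of the outgoing weights vanishes in $H_1(L_{\phi(v)})$;
\item at a vertex over $B_0$, the weights are not all parallel.
\end{enumerate}
A \emph{tropical disc} ending at $u\in B_0$ is defined in the same way, except that one leaf, the root, maps to $u$ and is exempt from (2) and (3).
\end{definition}

We drop the word ``rational'' from now on. A leaf other than the root lies over $\Delta$, and its weight is a multiple of the vanishing cycle. Sweep the cycles $w_e$ along the edges and fill in over the vertices. This gives a class $[C]$ in $\Lambda$, or in $\Gamma_u$ for a disc, and
\[
Z_{[C]}=e^{i\vartheta}\mm(C),\qquad \mm(C)=\sum_e\int_e|dZ_{w_e}|.
\]
We call $\mm(C)$ the \emph{mass}. Thus the class determines the phase and the mass. Cutting an edge at an interior point leaves a tropical disc behind the cut. If $\gamma$ is its class, the edge lies on the line $\Arg Z_\gamma=\vartheta$.

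We also consider tropical curves in the two local models, with $k$ labelled unbounded edges called \emph{ends}. In $\F$, condition (2) at the origin says that the $h$-components of the weights sum to zero. An end is specified by its outgoing weight $w_j\in\Z^2$, read in the coordinates $(x,h)$ at infinity, and by its moment $\kappa_j$. The outgoing moments at any vertex sum to zero. Hence $\sum\kappa_j=0$, and the moment of an oriented edge is the sum of the moments of the ends beyond it.

\subsection{Compactness}

\begin{lem}\label{compact}
\begin{enumerate}
\item Fix the weights of the ends in a local model. The curves with these ends have finitely many combinatorial types. Each type occurs at most once for given moments $\kappa$, and its vertices lie within $O(\max|\kappa_j|)$ of the origin.
\item Let $X_n\to X$ be nodal surfaces, and let $C_n$ be tropical curves of bounded mass for $X_n$, or discs of bounded mass whose roots converge in $B_0$. A subsequence has constant tree and weights, and converges. Contract the edges that shrink to points, and declare all points over $\Delta$ to be vertices. Unless the root edge is contracted, the limit is a tropical curve or disc for $X$.
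\item For fixed $X$ there are finitely many curves, and finitely many discs ending at $u$, in each class.
\end{enumerate}
\end{lem}

\begin{proof}
For a curve in $\F$ and generic $t>0$, let $F(t)$ be the sum of $|d\psi(w_e)|$ over the points of the curve where $\psi=t$. Convexity of $\psi$ and balancing imply that $F$ is nondecreasing. For small $t$, $F(t)$ is the sum of $\psi(w_e)$ over the edges leaving vertices at the origin. So any value of $F$ bounds both the number and the weights of these edges.

(1) For large $t$ we have $F(t)=\sum\psi(w_j)$. Vertices away from the origin have valency at least three, so the total number of edges is bounded. A non-horizontal edge crosses $h=0$ at most once, so balancing leaves finitely many possibilities for the weights. By condition (3), a vertex away from the origin is the intersection of two non-parallel lines, whose moments are partial sums of the $\kappa_j$. This proves (1) for $\F$, and the plane is easier.

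(2) Choose disjoint neighbourhoods $\{\psi\le r\}$ of the singular points, not containing the roots. On the annulus $r/2\le\psi\le r$, the integral of $F$ is at most a constant times the mass. Hence the edges adjacent to vertices over $\Delta$ have bounded number and weights, and the number of all edges is bounded.

Outside the sets $\{\psi<r/2\}$, the length of $C_n$ is bounded by a constant times its mass. By convexity, an edge must cross an annulus between two visits to these sets, so it makes boundedly many visits. Each visit is a straight segment. A subsequence therefore converges, and balancing again leaves finitely many possibilities for the weights.

Conditions (1) and (2) pass to the limit. So does (3): if all edges leaving a contracted subtree over $B_0$ were parallel, then all its edges would be parallel.

(3) By (2) it suffices to show that a convergent sequence of constant type and class is eventually constant. Each edge lies on a line $\Arg Z_\gamma=\vartheta$, where $\gamma$ is eventually constant. Each vertex over $B_0$ is a transverse intersection of two such lines.
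\end{proof}

\subsection{Multiplicities}

\begin{definition}\label{mult}
The multiplicity of a tropical curve or disc is
\[
\Mult(C)=\frac1{|\Aut C|}\prod_v m(v),
\]
where the root is omitted from the product and $m(v)$ is as follows.
\begin{enumerate}
\item For a trivalent vertex over $B_0$, $m(v)=[\,|w_1\wedge w_2|\,]$.
\item For a leaf whose weight is $k$ times a primitive vanishing cycle, with $k>0$, $m(v)=(-1)^{k-1}/(k[k])$.
\item For any other vertex, with outgoing weights $\mathbf w=(w_1,\dots,w_k)$, $m(v)=m(\mathbf w):=N(\mathbf w;\kappa)$ for generic $\kappa$. Here $N(\mathbf w;\kappa)$ is the sum of $\Mult$ over the curves with ends $(w_j,\kappa_j)$ in the local model at $\phi(v)$.
\end{enumerate}
\end{definition}

For generic $\kappa$, curves in the plane are trivalent. We will see that curves in $\F$ then have only leaves at the origin. So (3) is not circular. At $y=1$, rules (1) and (2) are those of \cite{L2}\cite{L3}.

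We repeatedly use the following gluing argument. Suppose that the data of a counting problem are perturbed slightly. The data are $X$ and the root, or the moments of the ends in a local model. For discs, assume that the root edge cannot contract in the limit of Lemma \ref{compact}(2).

Let $C$ be a solution of the unperturbed problem. Each of its edges lies on a line specified by a class or by a moment, and this line persists under the perturbation. At a vertex $v$ with weights $\mathbf w^v$, the displaced lines have small moments $\kappa^v$ with sum zero. Choose at every $v$ a curve in the local model with ends $(\mathbf w^v,\kappa^v)$. By Lemma \ref{compact}(1) their vertices are close to the points $\phi(v)$, so they fit together to a solution of the perturbed problem. By compactness, every solution for a small enough perturbation arises in this way from exactly one $C$. The choices are determined up to $\Aut C$. The perturbed count is therefore
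\begin{equation}\label{glue}
\sum_C\frac1{|\Aut C|}\prod_vN(\mathbf w^v;\kappa^v).
\end{equation}

\begin{prop}\label{local}
In both local models, $N(\mathbf w;\kappa)$ is independent of $\kappa$, generic or not.
\end{prop}

\begin{proof}
In the plane, independence of generic $\kappa$ is a known theorem, valid for arbitrary weights; see \cite[\S3]{Bl1} and also \cite{FS}. Now perturb an arbitrary $\kappa$ to a generic one. The entries of each $\kappa^v$ are the sums over the parts of a partition of the ends into nonempty sets, so $\kappa^v$ is generic. Then (\ref{glue}) proves the planar case.

In $\F$, a branch without ends has only horizontal edges, by balancing. So it contains no vertex away from the origin. It is therefore a single edge ending in a leaf, and it cannot be attached at the origin. Consequently each branch at a vertex at the origin contains an end, and the moments of its ends sum to zero.

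If no proper partial sum of the $\kappa_j$ vanishes, all vertices at the origin are therefore leaves. By (\ref{glue}) and the planar case, $N$ is locally constant on this set. If exactly one complementary pair of partial sums vanishes, the vertices at the origin have valency at most two. By (\ref{glue}), $N$ is the same on both sides of this hyperplane provided that this holds for $k=2$.

Let $k=2$ and $\kappa_1\ne0$, with $w_1=-(a,n)$, $w_2=(a',n)$ and $n\ge0$. If $n=0$, the only possible curve is a straight line, for either sign of $\kappa_1$. If $n>0$, the path joining the two ends crosses $h=0$ once, on the side determined by the sign of $\kappa_1$. There it absorbs some horizontal edges coming from leaves. If their weights are $k_1,\dots,k_r$, the vertex has multiplicity $\prod[k_ln]$, as one sees by separating these edges. So the count with total weight $j$ is the coefficient of $t^j$ in
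\[
\exp\sum_{k\ge1}\frac{(-1)^{k-1}[kn]}{k[k]}t^k=\prod_{l=0}^{n-1}(1+y^{n-1-2l}t).
\]
On the side $x>0$ we need $j=a'-a$. On the side $x<0$ the change of chart gives $j=n-(a'-a)$. The polynomial is palindromic, so the two counts agree.

Thus $m(\mathbf w)$ is well defined. For arbitrary $\kappa$, apply (\ref{glue}) to a generic perturbation, as in the plane.
\end{proof}

\subsection{Deformation Invariance}

\begin{definition}
For $\beta\in\Lambda$ with $Z_\beta\neq0$, let $N_\beta$ be the sum of $\Mult(C)$ over the tropical curves of class $\beta$. For $\gamma\in\Gamma_u$ with $\partial\gamma\ne0$, let $\tO(\gamma;u)$ be the same sum over the discs of class $\gamma$. We say that $(X,u)$ is on the \emph{wall} of $\gamma$ if $\gamma$ is a sum of classes of discs ending at $u$, all of the same phase, whose boundaries are not all parallel.
\end{definition}

\begin{thm}\label{inv}
\begin{enumerate}
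\item $\tO(\gamma;u)$ is locally constant in $(X,u)$ away from the wall of $\gamma$.
\item $N_\beta$ is independent of $X$, and depends only on $\beta^2$ and the divisibility of $\beta$.
\end{enumerate}
\end{thm}

\begin{proof}
If the root edge of a sequence of discs contracts, the limit point is on the wall. So (1), and the local constancy of $N_\beta$, follow from (\ref{glue}) and Proposition \ref{local}.

Let $\mathcal D$ be a component of $\{Z\in\Lambda\otimes\C:Z^2=0,\ Z\cdot\bar Z>0\}$. By the Torelli theorem and the surjectivity of the period map \cite{Hu}, the points of $\mathcal D$ orthogonal to no root parametrize elliptic K3 surfaces with irreducible fibres and a marking of $\Lambda$. The nodal surfaces with $Z_\beta\ne0$ form the complement of a proper analytic subset. This complement is connected, so $N_\beta$ is constant on it.

The stabilizer of $\mathcal D$ in $O(\Lambda)$ acts by changing the marking. By Eichler's criterion \cite[Proposition 3.3]{GHS}, it is transitive on primitive vectors of given square. This proves (2).
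\end{proof}

From now on $N_\beta$ denotes this invariant, for any nonzero $\beta\in\Lambda$.

\section{Degenerations to Other Singular Fibres}

\subsection{Type $I_2$ Singular Fibres}

\begin{lem}\label{root}
If $\rho^2=-2$ and $k\ge1$, then $N_{k\rho}=1/(k[k])^2$.
\end{lem}

\begin{proof}
Take a nodal deformation of a surface with a fibre of type $I_2$, one of whose components has class $\rho$. The mass $k|Z_\rho|$ is small, whereas crossing a fixed annulus requires a definite amount of mass. So a curve of class $k\rho$ stays near one singular fibre of the original surface, and its class forces this to be the $I_2$ fibre.

The two nodes there have the same vanishing cycle. By balancing, all weights are multiples of it. So there are no vertices over $B_0$, and every edge is the segment joining the two nodes. A vertex with two or more edges, all pointing the same way, has multiplicity zero, since the corresponding problem in $\F$ has no solution for generic $\kappa$. What remains is the single segment with weight $k$.
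\end{proof}

\subsection{Kummer Surfaces}
Let $P,M\subset\C$ be lattices. Let $X_0$ be the Kummer surface of $\C/2P\times\C/M$, with $\Omega=d\tu\wedge dz$, fibred over $B=(\C/2P)/{\pm1}$. In the rest of the paper $B_0$ refers to $X_0$. There are four singular fibres, of type $I_0^*$, over the points $s\in P/2P$. A lift $\tu\in\C\setminus P$ of $u$ identifies $H_1(L_u)$ with $M$, and $dZ_w=w\,d\tu$.

The components of each singular fibre span a copy of $D_4(-1)$ in $\Lambda$. Let $R$ be the sum of the four copies. We identify the dual of each with
\[
D=\Z^4\cup(\Z+\tfrac12)^4,
\]
with its usual norm $|\cdot|$. A class $\gamma\in\Gamma_u$ has two monodromy invariant quantities attached to it. Its intersection numbers with the components give $\lambda(\gamma)\in D^4$. Integrating the constant $2$-forms with one base and one fibre direction gives $\tau(\gamma)\in\C\otimes_\Z M$. The triple $(\partial\gamma,\tau,\lambda)$ determines $\gamma$. The central charge is $Z_0(\tau)$, where $Z_0:\C\otimes M\to\C$ is multiplication.

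The group $\Gamma_u$ is generated by $R$ and the classes obtained by carrying a cycle $w$ from $\tu$ to a point $p\in P$ and capping it off in the singular fibre. Such a class has $\tau=(\tu-p)\otimes w$, and $\lambda$ is supported at $s=[p]$. The coset of $\lambda_s$ depends only on $w$ modulo $2$. This gives an isomorphism $M/2M\cong D/D_4$, since both groups are the torsion in $H_1$ of the boundary of a neighbourhood of the fibre. By triality we may assume that the isomorphism is the same for all $s$. Write $D_w$ for the coset attached to $w$.

It follows that $\Lambda$ consists of the pairs $\beta=(\mu,\lambda)\in(P\otimes M)\oplus D^4$ with $\lambda_s\in D_{w_s}$, where
\[
\sum_sw_s\equiv0,\qquad\sum_ss\otimes w_s\equiv\mu\pmod2 .
\]
For given $\mu$ there are four solutions $(w_s)$ modulo $2$. They differ by adding a common element of $M/2M$, and one of them is
\begin{equation}\label{cosets}
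\begin{cases}
(0,0,0,0),&\mu\equiv0,\\
v\text{ at }s=0,a\text{ and }0\text{ elsewhere},&\mu\equiv a\otimes v\not\equiv0,\\
\text{an enumeration of }M/2M,&\det\mu\text{ odd}.
\end{cases}
\end{equation}
The intersection form is $\beta^2=\mu^2-|\lambda|^2$, where $\mu^2=\det\mu$ in suitably oriented bases of $P$ and $M$.

This form has signature $(2,2)$ on $\C\otimes M$. Its isotropic vectors are the decomposable tensors, and it is negative definite on $\ker Z_0$. Hence
\[
\cC_\vartheta=\{\tau:\ Z_0(\tau)\in e^{i\vartheta}\R_{\ge0},\ \tau^2\ge0\}
\]
is the closed forward cone in a space of signature $(1,2)$. It is convex, and two non-proportional elements of it have positive product.

Choose $P$ and $M$ general, so that $Z_0$ is injective on $P\otimes M$. For $\xi\in R\otimes\R$, let $X_\zeta$ be the deformation of $X_0$ with period
\[
Z_\zeta=Z_0+i\zeta\xi+c\,\zeta^2\bar Z_0,
\]
where the constant $c$ is fixed by $Z_\zeta^2=0$. We choose $\xi$ so that $X_\zeta$ is nodal for small $\zeta\ne0$. This is possible because such periods fill an open set as $Z_0$ and a complex $\xi$ vary, and the leading term of a nonzero power series in $\xi$ is nonzero at some real point. Over compact subsets of $B_0$ we identify the local systems $\Gamma$ for all small $\zeta$.

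Call a curve, disc or class for $X_\zeta$ \emph{tame} if its phase is within $\pi/4$ of $\Arg\zeta$. This condition excludes the very light curves inside the four clusters of nodes. The next lemma is uniform in $\lambda$.

\begin{lem}\label{est}
For each compact $K\subset B_0$ there is a constant $C_K$ with the following property. Given $\epsilon>0$, for all small $\zeta\ne0$, every tame curve and every tame disc ending in $K$ satisfies
\[
|\partial\gamma|+\|\tau(\gamma)\|\le C_K\mm,\qquad
\operatorname{dist}(\tau(\gamma),\cC_\vartheta)\le\epsilon\mm,\qquad
|Z_\zeta(\gamma)-Z_0(\gamma)|\le\epsilon\mm .
\]
Here $\gamma$, $\vartheta$ and $\mm$ are its class, phase and mass.
\end{lem}

\begin{proof}
Let $B(r)$ be the complement of the flat $r$-neighbourhoods of the four singular points. Choose $r_0$ with $K$ in the interior of $B(r_0)$, and then $r_1$ with $\log(r_0/r_1)=1/\epsilon$. On $B(r_1)$ the forms $dZ_w$ of $X_\zeta$ equal $w\,d\tu+o(|w|\,|d\tu|)$ as $\zeta\to0$. So
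\[
\sum_e\int_{e\cap B(r_1)}|w_e|\,|d\tu|\le2\mm .
\]
Since $\int_{r_1}^{r_0}dr/r=1/\epsilon$, there is a generic $r\in(r_1,r_0)$ with $r\sum_x|w_x|\le2\epsilon\mm$. The sum is over the points $x$ where the curve crosses $\partial B(r)$.

A $2$-chain over the neighbourhood of $p$ is determined by its boundary, up to $R+\Z f$. So it contributes $\sum\pm(\tilde x-p)\otimes w_x$ to $\tau$, and
\[
\Big\|\tau(\gamma)-\sum_e\int_{e\cap B(r)}d\tu\otimes w_e\Big\|\le2\epsilon\mm .
\]
The integrand is isotropic and its central charge has phase $\vartheta+o(1)$. This bounds $\|\tau\|$ and gives the second inequality, after rescaling $\epsilon$. For a disc, take a bump function $\varrho$ supported near the root and equal to $1$ there. Balancing gives $\partial\gamma=\sum_e\int_ew_e\,d\varrho$, which bounds $|\partial\gamma|$.

Regard $\lambda$ as an element of $R\otimes\Q$. The class $\gamma-\lambda$ depends linearly on $(\partial\gamma,\tau)$, so $Z_\zeta(\gamma-\lambda)=Z_0(\gamma)+o(\mm)$. Hence
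\[
Z_\zeta(\gamma)-Z_0(\gamma)=i\zeta\,(\xi\cdot\lambda)+o(\mm).
\]
The left side is within $O(\epsilon\mm)$ of the line $e^{i\vartheta}\R$, and the main term on the right lies on $i\zeta\R$. By tameness these lines meet at an angle of at least $\pi/4$. So both sides are $O(\epsilon\mm)$.
\end{proof}

\subsection{Limits of the Disc Counts}
A \emph{reduced class} at $u\in B_0$ is a pair $g=(w,\tau)$ with $0\ne w\in M$ and $\tau\in\tu\otimes w+P\otimes M$. The reduced class of $\gamma$ is $(\partial\gamma,\tau(\gamma))$. Parallel transport adds $d\tu\otimes w$ to $\tau$. The phase of $g$ is the argument of $Z_0(g):=Z_0(\tau)$. The locus where it equals $\vartheta$ is a half-line $l_g$ with direction $e^{i\vartheta}\bar w$, on which $|Z_0(g)|$ increases.

We say that $g$ \emph{occurs} at $u$ if there are $\zeta_n\to0$, $u_n\to u$ and tame discs for $X_{\zeta_n}$ ending at $u_n$ with reduced class $g$. This is a closed condition on $u$. By Lemma \ref{est}, it implies
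\begin{equation}\label{support}
\tau\in\cC_{\Arg Z_0(g)},\qquad |w|+\|\tau\|\le C_K|Z_0(g)|
\end{equation}
for $u$ in the interior of $K$. So, locally, only finitely many classes with bounded $|Z_0|$ occur.

We say that $u$ is on the \emph{wall} of $g$ if $g=\sum g_j$, where the $g_j=(w_j,\tau_j)$ occur at $u$ with the same phase and the $w_j$ are not all parallel. The wall meets $l_g$ in isolated points, because some $l_{g_j}$ is transverse to $l_g$.

Let $\mathcal O$ be the group algebra of $D^4$ over $\Q(y)$, with basis $e^\lambda$.

\begin{lem}\label{limit}
\begin{enumerate}
\item Suppose that $Z_0(g)\neq0$ at $u$ and that $u$ is not on the wall of $g$. For $u'$ near $u$ and small $\zeta$ with $|\Arg\zeta-\Arg Z_0(g)|<\pi/8$, put
\[
A(g;u)=\sum_\gamma\tO_\zeta(\gamma;u')\,e^{\lambda(\gamma)},
\]
summed over the tame $\gamma$ with reduced class $g$. The sum is finite and independent of $(\zeta,u')$. It is locally constant in $u$, and it vanishes unless $g$ occurs at $u$.
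\item Let $x\in l_g\cap B_0$, and let $x^-$ and $x^+$ lie on $l_g$ just before and just after $x$. Then
\[
A(g;x^+)-A(g;x^-)=\sum_{k\ge2}\frac1{k!}\sum_{g_1+\dots+g_k=g}m(-w_1,\dots,-w_k,w)\prod_jA(g_j;x_j^-).
\]
Here the $g_j$ occur at $x$ with the phase of $g$, the $w_j$ are not all parallel, and $x_j^-$ lies on $l_{g_j}$ just before $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{est}, the tame discs with reduced class $g$ have central charge close to $Z_0(g)$. So their phases stay away from the boundary of the tame range, and their masses are bounded. By Lemma \ref{compact} they have finitely many classes, locally uniformly in $(\zeta,u')$.

Suppose that $(X_{\zeta_n},u_n)$ were on the wall of a tame class reducing to $g$, with $\zeta_n\to0$ and $u_n\to u$. By Lemma \ref{est} the number of summands and their reduced classes would be bounded, and $u$ would be on the wall of $g$. So Theorem \ref{inv}(1) applies on the connected set of pairs $(\zeta,u')$ considered.

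(2) Let $\vartheta$ be the phase of $g$. Choose a small round neighbourhood $V$ of $x$. We may assume that any class with $|Z_0|\le2|Z_0(g)|$ which occurs with phase $\vartheta$ somewhere in $\bar V$ does so at $x$. Take $x^\pm,x_j^-\in\partial V$, and take $\zeta$ small with $\Arg\zeta=\vartheta$.

Consider a tame disc with reduced class $g$ ending at $x^+$, and the component of $\phi^{-1}(\bar V)$ containing its root. The edges of this component lie close to diameters of $V$, and its vertices lie close to $x$. So it is a planar tropical curve whose other ends enter $V$ near points $x_j^-$. The rest of the disc consists of $k$ tame discs ending at these entry points.

Conversely, take tame classes $\gamma_j$ reducing to the $g_j$ and carrying discs. The lines on which they have the phase of $\sum\gamma_j$ at $x^+$ pass close to $x$. By Proposition \ref{local}, the planar curves joining these lines to $x^+$ have total multiplicity $m(-w_1,\dots,-w_k,w)$, whatever the $\lambda(\gamma_j)$ are. Now sum over the $\gamma_j$. The term $k=1$ is $A(g;x^-)$.
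\end{proof}

Every disc has a leaf at a node, and crossing a fixed annulus requires a definite mass. So there is $\mm_0>0$ such that, for small $\zeta$, any disc of mass less than $2\mm_0$ stays in a small neighbourhood of one singular point $s=[p]$. Its class then has $\tau=(\tu-p)\otimes w$, and $\lambda$ is supported at $s$.

Two such classes have the same phase only if their boundaries are parallel. So there are no walls in this range, and after decreasing $\mm_0$ the element
\[
H_{s,w}=A\big((w,(\tu-p)\otimes w);u\big),\qquad0<|(\tu-p)w|<\mm_0,
\]
is independent of $u$. It involves only the $s$-th factor of $D^4$. Moving $\tu$ halfway around $p$ shows that $H_{s,-w}=H_{s,w}$. These are the local disc counts of the $I_0^*$ fibres. Let $I\subset\mathcal O$ be the ideal that they generate.

Put $A^{lin}(g)=H_{[p],w}$ if $\tau=(\tu-p)\otimes w$ for some $p\in P$, and $A^{lin}(g)=0$ otherwise.

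\begin{prop}\label{linear}
Away from the wall of $g$ we have $A(g;u)\equiv A^{lin}(g)$ modulo $I^2$. Equality holds if $\tau^2\le0$.
\end{prop}

\begin{proof}
We follow the attractor flow, as in \cite{KS2}. Call $\vartheta$ generic if it is not the phase of a nonzero element of $P\otimes M$. By local constancy it suffices to prove the congruence when $g$ has generic phase $\vartheta$.

Follow $l_g$ backwards to its origin, where $Z_0(g)=0$. If we meet a point $p\in P$, then $\tau$ lies in $P\otimes M$ there, so it vanishes by genericity. In that case $p$ is the origin of $l_g$, and $A(g)=H_{[p],w}$ near it. Otherwise the origin lies over $B_0$, and $A(g)=0$ near it by (\ref{support}). In both cases $A(g)$ starts out equal to $A^{lin}(g)$, and it undergoes finitely many jumps of the form in Lemma \ref{limit}(2) before reaching $u$.

We claim that all values of $A$ at phase $\vartheta$ lie in $I$. If not, let $\mm_1$ be the infimum of $|Z_0|$ over the exceptions. Then $\mm_1\ge\mm_0>0$. Choose an exception with $|Z_0|<2\mm_1$. Each term in each of its jumps has a factor with $|Z_0|<\mm_1$, so all its jumps lie in $I$. This is a contradiction. It follows that all jumps lie in $I^2$, which proves the congruence.

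Now let $\tau^2\le0$. The function $\tau^2$ is affine in $\tu$. If it takes negative values arbitrarily near $u$, both sides vanish, by (\ref{support}). Otherwise it vanishes identically, so $\tau\in\C\otimes w$, and we may again assume that the phase is generic. At a jump, the $\tau_j\in\cC_\vartheta$ have isotropic sum, so they are proportional to $\tau$. Choose $j$ with $w_j$ not parallel to $w$. Moving from $x$ to $x_j^-$ subtracts from $\tau_j$ a positive multiple of $e^{i\vartheta}\bar w_j\otimes w_j$. This is an isotropic element of $\cC_\vartheta$ not proportional to $\tau_j$, so $\tau_j^2$ becomes negative. Thus $A(g_j;x_j^-)=0$, and there are no jumps.
\end{proof}

\subsection{From Discs to Closed Curves}

\begin{prop}\label{closed}
For $0\ne\mu\in P\otimes M$, the sum
\[
\cN_\mu=\sum_{\beta=(\mu,\lambda)\in\Lambda}N_\beta\,e^\lambda
\]
is finite, and the following hold.
\begin{enumerate}
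\item If $\mu^2<0$, then $\cN_\mu=0$.
\item If $\mu=n\,a\otimes v$ with $a$ and $v$ primitive and $n>0$, then
\[
\cN_\mu=\frac12\sum_{jk=n}\ \sum_{s\in P/2P}H_{s,kv}H_{s+ja,kv}.
\]
\item If $\mu^2>0$, then $\cN_\mu\in I^3$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a primitive $b\in P$ and $\delta\in M$ with $\iota=(2b\otimes\delta)\cdot\mu\ne0$. Let $\alpha\subset B_0$ be the closed geodesic covered by a segment $[\tu_0,\tu_0+2b]$. Sweeping $\delta$ along $\alpha$ gives a torus of class $(2b\otimes\delta,0)$.

Let $\vartheta=\Arg Z_0(\mu)$. Only finitely many reduced classes with $|Z_0|\le2|Z_0(\mu)|$ occur near $\alpha$. Move $\tu_0$ so that $\alpha$ is transverse to their lines of phase $\vartheta$ and misses the intersections of non-parallel ones. Take $\zeta$ small with $\Arg\zeta=\vartheta$. By Lemma \ref{est}, a tame curve with $\tau=\mu$ is then transverse to $\alpha$ and has no vertex on it.

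Computing its intersection number with the torus gives $\iota=\sum_x\langle\delta,w_x\rangle$. The sum is over its crossings with $\alpha$, with each edge oriented to cross positively. A curve with a marked crossing is the same as an ordered pair of discs of equal phase and opposite boundaries, ending at a common point of $\alpha$. Their multiplicities multiply.

Fix such a pair of reduced classes $g,g'$, meeting $\alpha$ at $x$, and tame classes $\gamma,\gamma'$ reducing to them and carrying discs. By transversality there is exactly one point of $\alpha$ near $x$ where $\gamma$ and $\gamma'$ have the phase of $\gamma+\gamma'$. Summing over all tame $\beta=(\mu,\lambda)$ therefore gives
\begin{equation}\label{cut}
\iota\sum_{\beta\text{ tame}}N_\beta e^\lambda=\sum_{x\in\alpha}\ \sum_{g,g'}\langle\delta,w\rangle\,A(g;x)A(g';x).
\end{equation}
Here $g=(w,\tau)$ and $g'=(-w,\tau')$ occur at $x$ with phase $\vartheta$, $w$ crosses $\alpha$ positively, and $\tau+\tau'=\mu$. The right side does not depend on $\zeta$, and each fixed $\beta$ is tame for small $\zeta$. So $\cN_\mu$ is finite and $\iota\cN_\mu$ equals the right side.

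Since $\tau,\tau'\in\cC_\vartheta$, we get (1). If $A^{lin}(g)$ and $A^{lin}(g')$ are both nonzero, then $\mu=(p'-p)\otimes w$ for some $p,p'\in P$, so $\mu^2=0$. Hence (3) follows from Proposition \ref{linear}.

In case (2) both $\tau$ and $\tau'$ are isotropic, so $A=A^{lin}$ in (\ref{cut}). Choose $b$ so that $a,b$ is a basis of $P$. The terms correspond to the segments $[p,p+ja]$ that cross $[\tu_0,\tu_0+2b]$, with $w=kv$ and $jk=n$. They lie in two rows of $P$, with $j$ segments in each row. For given $j$ they contribute $k\langle\delta,v\rangle\cdot\frac j2\sum_sH_{s,kv}H_{s+ja,kv}$. Since $\iota=n\langle\delta,v\rangle$, this proves (2).
\end{proof}

\begin{rmk}
At $y=1$, the numbers $\tO(\gamma;u)$ have the same initial values and wall-crossing rule as the disc counts which \cite{L2} identifies with open Gromov--Witten invariants. Thus (\ref{cut}) expresses closed invariants quadratically in open ones. We do not use this interpretation.
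\end{rmk}

Fix bases $a,b$ of $P$ and $v,v'$ of $M$ such that
\begin{equation}\label{mun}
\mu_n=a\otimes v+2n\,b\otimes v'
\end{equation}
has square $2n$. We choose $v$ so that $D_v$ contains $(1,0,0,0)$. The $\mu_n$ are primitive and congruent to $a\otimes v$ modulo $2$.

\begin{cor}\label{negative}
Formula (\ref{formula}) holds when $\beta^2<0$.
\end{cor}

\begin{proof}
Multiples of roots are covered by Lemma \ref{root}. For $n<0$, (\ref{cosets}) gives a primitive class $(\mu_n,\lambda)$ with $|\lambda|^2=2$, of square $2n-2$. Its multiples have $N_\beta=0$ by Proposition \ref{closed}(1). By Theorem \ref{inv}(2), this covers all remaining cases.
\end{proof}

\subsection{Type $I_0^*$ Singular Fibres}
Define a character of $D$ by
\[
\chi(\lambda)=(-1)^{\lambda_2+\lambda_4}\,y^{\lambda_3+\lambda_4}.
\]
Both exponents are integers. We use the same character on each factor of $D^4$, and write $E(\chi)$ for the value of $E\in\mathcal O$ at it.

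Each of the three nonzero cosets of $D_4$ in $D$ has eight vectors of norm one. On each of these sets $\chi$ takes the values
\[
1,\ 1,\ -1,\ -1,\ y,\ y^{-1},\ -y,\ -y^{-1}.
\]
For primitive $w\in M$, let $\pi_{s,k}$ be the sum of $e^{k\omega}$ over the eight such vectors $\omega\in D_w$ in the $s$-th factor. Its value $\pi_k(\chi)$ is $0$ for odd $k$, and $2[2l]^2/[l]^2$ for $k=2l$.

\begin{prop}\label{I0}
For primitive $w\in M$ and $k\ge1$,
\[
H_{s,kw}=\pm E_{s,k},\qquad E_{s,k}=\frac{\pi_{s,k}-\pi_k(\chi)}{k[k]},
\]
with a sign independent of $s$. In particular every element of $I$ vanishes at $\chi$.
\end{prop}

\begin{proof}
We compute $\cN_\mu$ for $\mu=n\,p\otimes w$, with $p\in P$ primitive, modulo constants. A class $(\mu,\lambda)$ has square $-|\lambda|^2$. So, by Corollary \ref{negative}, only multiples of roots contribute.

By (\ref{cosets}), the roots $(jp\otimes w,\lambda)$ with $j$ odd have $\lambda$ equal to a pair of norm one vectors of $D_w$, in factors $s$ and $s+p$. For $j$ even, $\lambda$ is a root of one copy of $D_4$. Such a root is uniquely a sum of two non-proportional norm one vectors of $D_w$. Hence, modulo constants,
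\[
\cN_\mu\equiv\frac12\sum_{jk=n}\sum_s\frac{\pi_{s,k}\pi_{s+jp,k}}{k^2[k]^2}
-\frac12\sum_{2jl=n}\sum_s\frac{\pi_{s,2l}}{l^2[l]^2}
\equiv\frac12\sum_{jk=n}\sum_sE_{s,k}E_{s+jp,k}.
\]
The second congruence uses $\pi_{2l}(\chi)/(2l[2l])^2=1/(2l^2[l]^2)$.

Compare this with Proposition \ref{closed}(2), and use induction on $n$. The terms with $k<n$ agree. So
\[
\sum_s\big(H_{s,nw}H_{s+p,nw}-E_{s,n}E_{s+p,n}\big)
\]
is constant. The two pairs $\{s,s+p\}$ involve disjoint variables, so each summand is constant. Thus
\[
H_{s,nw}\otimes H_{s+p,nw}=E_{s,n}\otimes E_{s+p,n}+c\cdot1\otimes1
\]
for some $c\in\Q(y)$. The $E_{s,n}$ are not constant, so the right side has tensor rank two unless $c=0$. Hence $H_{s,nw}=t_sE_{s,n}$ with $t_st_{s+p}=1$. This holds for all three nonzero classes of $p$ in $P/2P$, so the $t_s$ are equal to a common sign.
\end{proof}

\begin{rmk}
Up to the sign, which we do not need, this is the known spectrum of $SU(2)$ gauge theory with four flavours \cite{SW}. It also appears in the scattering diagram of the cubic surface \cite{GHKS}\cite{Bo2}. The argument above derives it from the invariance of the closed counts.
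\end{rmk}

\section{Proof of the Correspondence Theorem}

Let $N^*_\beta$ be the right side of (\ref{formula}), and define $\cN^*_\mu$ from it as $\cN_\mu$ is defined from $N_\beta$. Introduce the theta series
\[
\Theta_w=\sum_{\lambda\in D_w}q^{|\lambda|^2/2}e^\lambda,\qquad
\Theta^\mu=\sum_{(\mu,\lambda)\in\Lambda}q^{|\lambda|^2/2}e^\lambda .
\]
By (\ref{cosets}), $\Theta^\mu$ is a sum of four products of four series $\Theta_w$. Write $[q^n]$ for the coefficient of $q^n$, and $\Theta^\mu_{(k)}$ for the result of replacing $e^\lambda$ by $e^{k\lambda}$. Then
\begin{equation}\label{Nstar}
\cN^*_\mu=\sum_{k\mid\mu}\frac1{k^2[k]^2}\,[q^{\mu^2/2k^2}]\,\frac{\Theta^{\mu/k}_{(k)}}{\Phi(y^k,q)} .
\end{equation}

\subsection{Two Theta Function Identities}
We use the Jacobi theta functions
\begin{align*}
\vartheta_{3}(x;q)&=\sum_{n\in\Z}q^{n^2/2}x^n=\prod_{n\ge1}(1-q^n)(1+xq^{n-\frac12})(1+x^{-1}q^{n-\frac12}),\\
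\vartheta_{2}(x;q)&=q^{\frac18}(x^{\frac12}+x^{-\frac12})\prod_{n\ge1}(1-q^n)(1+xq^n)(1+x^{-1}q^n),\\
\vartheta_{1}(x;q)&=q^{\frac18}(x^{\frac12}-x^{-\frac12})\prod_{n\ge1}(1-q^n)(1-xq^n)(1-x^{-1}q^n),
\end{align*}
and $\vartheta_4(x;q)=\vartheta_3(-x;q)$. We omit the second argument when it is $q$. Jacobi's identity reads
\begin{equation}\label{jacobi}
\vartheta_3(1)^2\vartheta_3(x)^2-\vartheta_4(1)^2\vartheta_4(x)^2=\vartheta_2(1)^2\vartheta_2(x)^2 .
\end{equation}
We abbreviate
\[
\theta_j=\vartheta_j(y^2;q^2),\qquad\theta_j^0=\vartheta_j(1;q^2),\qquad\eta=q^{\frac1{12}}\prod_{n\ge1}(1-q^{2n}),
\]
and put $\varphi(y,q)=(y-y^{-1})^2\Phi(y,q)$. Let $\nabla$ be the derivation $e^\lambda\mapsto\lambda_3e^\lambda$, and let $\nabla_s$ be this derivation on the $s$-th factor.

\begin{lem}\label{theta1}
We have $\Theta_w(\chi)=0$ for $w\notin2M$. If $\mu\equiv a\otimes v$ modulo $2$, then
\[
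(\nabla_0\nabla_a\Theta^\mu)(\chi)=\varphi(y,q).
\]
\end{lem}

\begin{proof}
Changing the signs of $\lambda_1$ and $\lambda_2$ preserves each half-integral coset and multiplies $\chi$ by $-1$ on it. So the series of these two cosets vanish at $\chi$.

On $\Z^4$ the character is given by $(x_1,\dots,x_4)=(1,-1,y,-y)$, and $\Theta_0\pm\Theta_v=\prod_j\vartheta_3(\pm x_j)$. The product formula gives $\vartheta_3(y)\vartheta_4(y)=\theta_4^0\theta_4$. Hence
\[
\Theta_v(\chi)=0,\qquad\Theta_0(\chi)=(\theta_4^0)^3\theta_4,\qquad
(\nabla\Theta_v)(\chi)=(\theta_4^0)^2\sum_{j+k\text{ odd}}(-1)^kj\,q^{\frac{j^2+k^2}2}y^{j+k}.
\]
Put $r=j+k$, $r'=j-k$ and $\varepsilon(r)=(-1)^{(r-1)/2}$. Since $\sum_{r'\text{ odd}}\varepsilon(r')q^{r'^2/4}=0$, the last sum equals
\[
\Big(\sum_{r\text{ odd}}\varepsilon(r)q^{r^2/4}y^r\Big)\Big(\sum_{r'\text{ odd}}\varepsilon(r')\frac{r'}2q^{r'^2/4}\Big)=\theta_1\eta^3 .
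\]
Therefore
\begin{equation}\label{sqrt}
(\Theta_0\nabla\Theta_v)(\chi)=(\theta_4^0)^5\eta^3\theta_1\theta_4
=q^{\frac12}(y-y^{-1})\prod_{n\ge1}(1-q^n)^{10}(1-y^2q^n)(1-y^{-2}q^n).
\end{equation}
In $\nabla_0\nabla_a\Theta^\mu$, only the product with $\Theta_0$ in the two undifferentiated factors survives at $\chi$. Its value is the square of (\ref{sqrt}), which is $\varphi$.
\end{proof}

\begin{lem}\label{theta2}
$\cN^*_\mu(\chi)=0$ for all $\mu\neq0$.
\end{lem}

\begin{proof}
Put $\chi^-=\chi$ and $\chi^+(\lambda)=y^{\lambda_3+\lambda_4}$. Define
\[
F^\pm(\nu;y)=[q^{\nu^2/2}]\,\frac{\Theta^\nu(\chi^\pm)}{\varphi(y,q)} .
\]
In (\ref{Nstar}), the term $k$ evaluated at $\chi$ is $(y-y^{-1})^2k^{-2}F^\pm(\mu/k;y^k)$, with sign $+$ for even $k$ and $-$ for odd $k$. By Lemma \ref{theta1}, $F^-(\nu)=0$ unless $2\mid\nu$. Hence
\[
\frac{\cN^*_\mu(\chi)}{(y-y^{-1})^2}=\sum_{2k\nu=\mu}\frac1{k^2}\Big(F^-(2\nu;y^k)+\frac14(F^+-F^-)(\nu;y^{2k})\Big).
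\]
It suffices to prove that
\begin{equation}\label{dup}
F^-(2\nu;y)+\tfrac14(F^+-F^-)(\nu;y^2)=0 .
\end{equation}

By (\ref{sqrt}), $F^-(2\nu;y)$ is the coefficient of $q^{2\nu^2}$ in
\[
\frac{\Theta_0(\chi)^4}{\varphi}=\frac{(\theta_4^0\theta_4)^2}{\eta^6\theta_1^2}.
\]
The substitution $q\mapsto-q$ replaces $\theta_4^0\theta_4$ by $\theta_3^0\theta_3$ and changes the sign of the denominator. By (\ref{jacobi}), the even part of this series is
\begin{equation}\label{even}
-\frac{(\theta_2^0\theta_2)^2}{2\eta^6\theta_1^2}.
\end{equation}

Next put $S=\Theta_0(\chi^+)$ and $V=\Theta_v(\chi^+)$. Then $S+V=\vartheta_3(1)^2\vartheta_3(y)^2$ and $S-V=\vartheta_4(1)^2\vartheta_4(y)^2$, so $\Theta_0(\chi)^2=S^2-V^2$. By (\ref{jacobi}), the series of all three nonzero cosets take the same value $V=\frac12\vartheta_2(1)^2\vartheta_2(y)^2$ at $\chi^+$. In the three cases of (\ref{cosets}), $\Theta^\nu(\chi^+)-\Theta^\nu(\chi^-)$ equals
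\[
S^4+3V^4-(S^2-V^2)^2=2S^2V^2+2V^4,\qquad2S^2V^2+2V^4,\qquad4SV^3 .
\]
In the first two cases $\nu^2$ is even and the series has integral exponents. In the third, $\nu^2$ is odd and the exponents lie in $\Z+\frac12$. So in all cases $(F^+-F^-)(\nu;y)=[q^{\nu^2/2}]\,G/\varphi$, where
\[
G(y,q)=2V^2(S+V)^2=\tfrac12\big(\vartheta_2(1)\vartheta_3(1)\vartheta_2(y)\vartheta_3(y)\big)^4 .
\]
The product formulas give $\vartheta_2(y^2;q^4)\vartheta_3(y^2;q^4)=\frac12\theta_2^0\theta_2$, and
\[
G(y^2,q^4)=2^{-9}(\theta_2^0)^{12}\theta_2^4,\qquad
\varphi(y^2,q^4)=2^{-10}(\theta_2^0)^{10}\eta^6\theta_1^2\theta_2^2 .
\]
Thus $\frac14(F^+-F^-)(\nu;y^2)$ is the coefficient of $q^{2\nu^2}$ in $(\theta_2^0\theta_2)^2/(2\eta^6\theta_1^2)$. This cancels (\ref{even}) and proves (\ref{dup}).
\end{proof}

\subsection{Induction on the Divisibility}

\begin{proof}[Proof of Theorem \ref{main}]
Finiteness is Lemma \ref{compact}(3). We prove $N_\beta=N_\beta^*$ by induction on the divisibility $d$ of $\beta$. Assume it for all smaller divisibilities. Let $\beta_h$ be a primitive class of square $2h$, and put
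\[
U(q)=\sum_h\big(N_{d\beta_h}-N^*_{d\beta_h}\big)q^h .
\]
This is well defined by Theorem \ref{inv}(2). By Corollary \ref{negative} it has no negative powers of $q$.

Let $n\ge1$ and $\mu=d\mu_n$, with $\mu_n$ as in (\ref{mun}). The divisibility of a class $(\mu,\lambda)$ divides $d$. It equals $d$ exactly when the class is $d$ times a class $(\mu_n,\lambda')$. The series $\Theta=\Theta^{\mu_n}$ does not depend on $n$, and the inductive hypothesis gives
\begin{equation}\label{diff}
\cN_\mu-\cN^*_\mu=[q^n]\big(U(q)\,\Theta_{(d)}\big).
\end{equation}
Define a linear functional $\ell$ on $\mathcal O$ by
\[
\ell(E)=\begin{cases}(\nabla_0\nabla_aE)(\chi),&d\text{ odd},\\E(\chi),&d\text{ even}.\end{cases}
\]
Since $\mu^2>0$, Propositions \ref{closed}(3) and \ref{I0} show that $\cN_\mu$ vanishes to third order at $\chi$. So $\ell(\cN_\mu)=0$.

We also have $\ell(\cN^*_\mu)=0$. For even $d$ this is Lemma \ref{theta2}. For odd $d$, each $k$ in (\ref{Nstar}) is odd and $\Theta^{\mu/k}=\Theta$. Lemma \ref{theta1}, with $y^k$ in place of $y$, gives
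\[
\ell(\Theta_{(k)})=k^2(y^k-y^{-k})^2\,\Phi(y^k,q).
\]
So each term of (\ref{Nstar}) becomes the coefficient of a positive power of $q$ in a constant, and it vanishes.

Applying $\ell$ to (\ref{diff}), we find that $[q^n]\big(U(q)\,\ell(\Theta_{(d)})\big)=0$ for all $n\ge1$. On the other hand,
\[
\ell(\Theta_{(d)})=\begin{cases}d^2(y^d-y^{-d})^2\,q+O(q^2),&d\text{ odd},\\2(4+2y^d+2y^{-d})^2\,q+O(q^2),&d\text{ even}.\end{cases}
\]
The leading coefficient is nonzero, so $U=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corr}]
The theorem of Pandharipande and Thomas \cite{PT} states that, for every curve class $\hat\beta$ and $y=e^{i\hbar/2}$,
\[
\sum_{g\ge0}R_g(\hat\beta)\hbar^{2g-2}=\sum_{k\mid\hat\beta}\frac{c_{\hat\beta^2/2k^2}(y^k)}{k\,(2\sin(k\hbar/2))^2}.
\]
The class $\hat\beta+jf$ has square $\beta^2$ and divisibility $\gcd(d,j)$. For $k\mid d$, the proportion of $j\in\{0,\dots,d-1\}$ divisible by $k$ is $1/k$. Since $\sin(k\hbar/2)=[k]\sin(\hbar/2)$, averaging over $j$ gives (\ref{formula}) divided by $(2\sin(\hbar/2))^2$.
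\end{proof}

\end{document}
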